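\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A sharp lower bound on the dimension of limit sets, applied to pairs of pants, moduli spaces, and the bottom of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this note we find the least Hausdorff dimension of the limit set of a finitely generated Fuchsian group whose convex core has a given ratio of perimeter to area. The minimum is attained exactly by the finite index subgroups of one explicit copy of $\mathbb Z/2*\mathbb Z/3$. As a first application we determine, for every total boundary length, the pairs of pants of least dimension. As a second application we find all minimisers of the entropy on the moduli space of bordered surfaces of any topological type. As a third application we obtain a sharp upper bound on the bottom of the spectrum of the Laplacian. The proof constructs a test function and does not use a computer.
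\end{abstract}

\section{Introduction}

The Hausdorff dimension of the limit set of a Fuchsian group can be computed accurately in individual examples, but no closed formula for it is known. This makes it difficult to decide which groups in a family have the smallest dimension. We will answer this question when the ratio of the perimeter of the convex core to its area is prescribed.

Throughout, $\Gamma<\mathrm{PSL}_2(\mathbb R)$ is a finitely generated non-elementary Fuchsian group of infinite covolume, and $\delta(\Gamma)$ is the Hausdorff dimension of its limit set. The convex core $\Sigma$ of $\Gamma\backslash\mathbb H^2$ has finite area $|\Sigma|$ and positive boundary length $|\partial\Sigma|$. We put
$$
w(\Gamma)=\frac{\pi}{6}\cdot\frac{|\partial\Sigma|}{|\Sigma|}.
$$
For a torsion-free group this is $|\partial\Sigma|/(12|\chi(\Sigma)|)$.

Given $w>0$, take the right-angled hexagon with three alternate sides of length $2w$. Its six symmetries which permute these sides, together with the reflections in the other three sides, generate a discrete group. Let $\Gamma_w\cong\mathbb Z/2*\mathbb Z/3$ be the orientation preserving subgroup and let $\delta_w=\delta(\Gamma_w)$.

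\begin{thm}\label{main}
Let $w=w(\Gamma)$. Then
$$
\delta(\Gamma)\ge\delta_w,
$$
with equality if and only if $\Gamma$ is conjugate to a finite index subgroup of $\Gamma_w$.
\end{thm}

Two sharp results of this shape were known. Bavard~\cite{Bavard} bounded the shortest orthogeodesic and the covering radius of the boundary in terms of the same ratio. Kapovich--Nagnibeda~\cite{KN} and Lim~\cite{Lim} showed that equilateral trivalent graphs minimise the entropy among metric graphs of given rank and total length. For $\delta(\Gamma)$ itself, the earlier estimates that we know are asymptotic or not sharp. See \cite{PS,Tapie} for short boundaries, \cite[Appendix A]{BHMM} for degenerating surfaces, and the recent paper of Basmajian and Parlier~\cite{BP} for upper bounds.

We now describe three consequences of Theorem~\ref{main}.

\subsection*{Application I: Pairs of pants}

A hyperbolic pair of pants is determined by its boundary lengths $\ell_1,\ell_2,\ell_3\ge0$, where length zero means a cusp. Pollicott and Vytnova~\cite{PV} studied the type and location of the extrema of the dimension on the simplex $\ell_1+\ell_2+\ell_3=L$. There is an earlier numerical study of a related family by Baragar~\cite{Baragar}. As far as we know, the problem of determining the global minimum has remained open.

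\begin{thm}\label{pants}
For every $L>0$, the minimum of the dimension on the simplex $\ell_1+\ell_2+\ell_3=L$ is $\delta_{L/12}$. It is attained at exactly four points, namely
$$
\Bigl(\frac L3,\frac L3,\frac L3\Bigr)\quad\text{and the permutations of}\quad\Bigl(\frac{2L}3,\frac L6,\frac L6\Bigr).
$$
\end{thm}

We do not claim the discovery of these four points, which as we recall appear in~\cite{PV} as critical points. The new assertions are that they are global minimisers for every $L$ and that there are no others.

\subsection*{Application II: Entropy on moduli space}

The number $\delta(\Gamma)$ is also the topological entropy of the geodesic flow. Its minimisers can be listed for every topological type.

\begin{thm}\label{moduli}
Let $n\ge1$, $2g-2+n>0$ and $L>0$. Among oriented hyperbolic surfaces of genus $g$ with $n$ boundary geodesics or cusps and total boundary length $L$, the least entropy is $\delta_w$, where
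$$
w=\frac{L}{12(2g-2+n)}.
$$
The minimisers correspond bijectively to the trivalent ribbon graphs of genus $g$ with $n$ faces. A face with $k$ sides gives a boundary geodesic of length $2kw$.
\end{thm}

For instance, among one-holed tori of a given boundary length, the one with a symmetry of order six is the unique minimiser.

\subsection*{Application III: The bottom of the spectrum}

Let $\lambda_0(\Gamma)\le\frac14$ be the bottom of the $L^2$ spectrum of $\Gamma\backslash\mathbb H^2$. It is small when the perimeter of the core is small compared with its area~\cite{PS,Tapie}. The next result is the optimal form of this principle.

\begin{thm}\label{spectrum}
Let $w=w(\Gamma)$. Then $\lambda_0(\Gamma)\le\lambda_0(\Gamma_w)$. If $\delta_w\ge\frac12$, then equality holds only when $\Gamma$ is conjugate to a finite index subgroup of $\Gamma_w$.
\end{thm}

Section~\ref{sec:prelim} contains the background. Theorem~\ref{main} is proved in \S\ref{sec:est} and the three applications in \S\ref{sec:app}. One explicit estimate is left to the appendix.

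\section{Definitions and background}\label{sec:prelim}

We use Fermi coordinates $(r,t)$ about a geodesic $\{r=0\}$, in which the metric is $dr^2+\cosh^2r\,dt^2$. The Killing fields are spanned by $\partial_t$ and $e^{\pm t}(\partial_r\mp\tanh r\,\partial_t)$. A Killing field has constant inner product with the unit tangent of any geodesic. In particular, $t$ is monotone along geodesics.

\subsection{The Patterson--Sullivan function}

We need the following results of Patterson and Sullivan \cite{Patterson,S79,S84}. The number $\delta=\delta(\Gamma)$ lies in $(0,1)$ and equals the exponential growth rate of an orbit. The limit set carries a conformal probability measure $\mu$ of exponent $\delta$ without atoms. If $\Gamma$ is convex cocompact, then $\mu$ is the only conformal probability measure, of any exponent, supported on the limit set. If $\mathcal P$ denotes the Poisson kernel, then
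$$
U_\Gamma(x)=\int\mathcal P(x,\zeta)^\delta\,d\mu(\zeta)
$$
is positive and $\Gamma$-invariant, and $\Delta U_\Gamma=-\delta(1-\delta)U_\Gamma$.

Along a unit speed geodesic, $y=1/\mathcal P(\cdot,\zeta)$ satisfies $y''=y$ and $|y'|\le y$. Hence, for every unit vector $\mathbf e$,
\begin{equation}\label{universal}
|\nabla U_\Gamma|\le\delta U_\Gamma,\qquad \Hess U_\Gamma(\mathbf e,\mathbf e)\le\delta^2U_\Gamma.
\end{equation}

Take Fermi coordinates about a boundary geodesic of the convex hull of the limit set, with $r>0$ on the side of the hull. Then
$$
U_\Gamma(r,t)=\int_{\mathbb R}\bigl(\cosh r\cosh(t-t')-\sinh r\bigr)^{-\delta}\,d\nu(t')
$$
for a periodic measure $\nu$. It follows that $\partial_rU_\Gamma>0$ for $r\le0$, and that
\begin{equation}\label{funnel}
U_\Gamma(r,t)=e^{\delta r}V(e^{2r},t),\qquad V\text{ smooth and positive on }[0,\infty)\times\mathbb R.
\end{equation}
For each Killing field $X$, the ratio $XU_\Gamma/U_\Gamma$ is therefore also a smooth function of $(e^{2r},t)\in[0,\infty)\times\mathbb R$.

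\subsection{The model group}\label{ss:model}

Define $a>0$ by $2\sinh a\sinh w=1$, and let
$$
T=\{0\le t\le w,\ r\le\rho_*(t)\},\qquad\text{where }\tanh\rho_*(t)=\tanh a\cosh(w-t).
$$
Put $h=\rho_*(0)$. The polygon $T$ has a vertex $m=(a,w)$ of angle $\pi/2$ and a vertex $v=(h,0)$ of angle $\pi/3$. Its sides are the segment $E=[m,v]$, whose length we call $d$, and two rays $E_0\subset\{t=0\}$ and $E_w\subset\{t=w\}$. We orient $E$ from $m$ to $v$, and the rays by increasing $r$.

The set $T\cap\{r\ge0\}$ is a quadrilateral with three right angles. It is one sixth of the hexagon in the introduction. The formulae of \cite[\S2.3]{Buser} give
\begin{equation}\label{trig}
\begin{gathered}
\cosh h=\tfrac2{\sqrt3}\cosh a,\qquad \cosh d=\tfrac2{\sqrt3}\cosh w,\qquad \sinh h=\tfrac1{\sqrt3}\coth w,\\
\sinh d=\sinh w\cosh h,\qquad \tanh h\tanh d=\tfrac12 .
\end{gathered}
\end{equation}
We write $S_*=\sinh\rho_*$. The area of the quadrilateral is $\int_0^wS_*\,dt=\pi/6$.

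The reflections in the sides of $T$ generate the group from the introduction, and the images of $T$ tile $\mathbb H^2$. The images of the quadrilateral tile the convex hull, so $\Gamma_w$ is convex cocompact and $w(\Gamma_w)=w$. The images of $E$ form a trivalent tree $\mathcal T_w$ with edges of length $2d$ and angles $2\pi/3$. Since $\Gamma_w$ is transitive on the oriented edges, it is the full stabiliser of $\mathcal T_w$ in $\mathrm{PSL}_2(\mathbb R)$.

Project each quadrilateral to $\mathcal T_w$ along the lines $t=\text{const}$. This defines a map on the hull which is $1$-Lipschitz if the edges of the tree are given length $2w$. Counting orbit points gives
\begin{equation}\label{crude}
\delta_w\le\frac{\log2}{2w}.
\end{equation}

\begin{notation}
From now on $s=\delta_w$, $\lambda=s(1-s)$ and $U=U_{\Gamma_w}$. We write $K=-U_t$, and $\eta$ denotes the derivative of $U$ along $E$ with respect to arc length.
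\end{notation}

By uniqueness of $\mu$, the function $U$ is invariant under the reflections. Thus $\nabla U$ is tangent to each side of $T$ and vanishes at $m$ and $v$. On $E$ we have
\begin{equation}\label{onE}
K=\eta\cosh a,\qquad U_r=\eta\sin\beta,
\end{equation}
where $\beta\in[0,\pi/6]$ is the angle between $E$ and the curve $r=\text{const}$.

\subsection{The spine}\label{ss:spine}

Suppose that $\Gamma$ is torsion-free, and let $\rho$ be the distance to $\partial\Sigma$. The \emph{spine} $G\subset\Sigma$ consists of the points with at least two shortest segments to $\partial\Sigma$. We recall its structure (cf.\ \cite{BE,Mondello}). It is a finite graph with geodesic edges and vertices of degree at least three, and at least one infinite edge enters each cusp. The perpendiculars from $\partial\Sigma$, stopped on $G$, sweep out $\Sigma$. Finitely many of them run into a cusp without meeting $G$.

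If the cusps are filled in and added to $G$, then the surface retracts onto the graph. Hence the number of edges minus the number of vertices of $G$ is $|\chi(\Sigma)|$. Put $N=6|\chi(\Sigma)|$. Counting degrees gives
\begin{equation}\label{euler}
2\,\#\{\text{edges}\}\le N,
\end{equation}
with equality only if there are no cusps and $G$ is trivalent.

An edge $e$ lifts to part of the geodesic equidistant from two boundary geodesics. In Fermi coordinates about either of them, this geodesic is
\begin{equation}\label{edge}
\tanh\rho=\tanh a_e\cosh t
\end{equation}
for some $a_e>0$. We call its point $t=0$ the \emph{foot} of $e$; it need not lie on $e$.

\emph{All lengths, derivatives and integrals on $G$ refer to the parameter $t$.} Writing $S=\sinh\rho$, we have $|\partial\Sigma|=2\int_G1$ and $|\Sigma|=2\int_GS$. By the Gauss--Bonnet theorem, for $w=w(\Gamma)$,
\begin{equation}\label{totals}
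\int_G1=Nw,\qquad\int_GS=\frac{N\pi}6=N\int_0^wS_*.
\end{equation}

\begin{lemma}\label{vertex}
Suppose that $\rho$ does not decrease on leaving a vertex along an edge $e$. Then $\rho$ strictly decreases on leaving it along any other edge $e'$, and $a_{e'}<a_e$.
\end{lemma}

\begin{proof}
The shortest segments to $\partial\Sigma$ cut a neighbourhood of the vertex into at least three sectors, of angles $2\gamma_i$ with $\sum\gamma_i=\pi$. The $i$th edge bisects the $i$th sector. Along it $\rho$ has initial slope $-\cos\gamma_i$ with respect to hyperbolic length, and $\cosh a_{e_i}=\cosh\rho\sin\gamma_i$. If $\gamma_1\ge\pi/2$, then $\gamma_i<\pi-\gamma_1\le\pi/2$ for $i\ne1$. This gives both claims.
\end{proof}

\section{The dimension estimate}\label{sec:est}

The proof of Theorem~\ref{main} has three ingredients.
\begin{enumerate}
\item A positive supersolution shows that, if $\delta(\Gamma)\le s$, then every test function has non-negative renormalised energy (\S\ref{ss:minmax}). This is the classical argument of Picone and Barta. The renormalisation makes it useful also for $s\le\frac12$, where the $L^2$ spectrum does not detect the dimension.
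\item The function $\lambda U^2-|\nabla U|^2$ has two monotonicity properties on $T$ (\S\ref{ss:shape}). We use nodal sets of derivatives along Killing fields, together with a deformation, as in the work of Judge--Mondal~\cite{JM} and Hatcher~\cite{Hatcher} on hot spots.
\item A folding map $G\to[0,w]$ transplants $U$ to the given surface (\S\ref{ss:fold}). The folding is in the spirit of Dubinin's dissymmetrization~\cite{Dubinin}, and the inequality it satisfies is a relative of the moment theorem of Fejes T\'oth~\cite{FT}.
\end{enumerate}
Comparisons on Voronoi cells have recently been used for the Coulomb energy in the Euclidean plane \cite{OpenAI,MS}. In particular, signed contributions from edges which miss their foot also occur in~\cite{MS}.

\subsection{The test function inequality}\label{ss:minmax}

Let $\Gamma$ be torsion-free and let $r$ be the signed distance to $\partial\Sigma$ on $\Gamma\backslash\mathbb H^2$, negative in the funnels. Define
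$$
Q_R(u)=\int_{r\ge-R}\bigl(|\nabla u|^2-\lambda u^2\bigr)+s\int_{r=-R}u^2 .
$$

\begin{lemma}\label{minmax}
Assume that $\delta(\Gamma)\le s$. Let $u$ be locally Lipschitz, constant near each cusp, and $O(e^{sr})$ in the funnels. Then $\liminf_{R\to\infty}Q_R(u)\ge0$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(\Gamma)$, $F=U_\Gamma^{s/\delta}$ and $Z=\nabla\log F$. By \eqref{universal}, $Z$ is bounded and
$$
\dv Z+|Z|^2=\frac{\Delta F}F=-s(1-\delta)+\frac{s(s-\delta)}{\delta^2}|\nabla\log U_\Gamma|^2\le-\lambda.
$$
Therefore
$$
0\le|\nabla u-uZ|^2\le|\nabla u|^2-\lambda u^2-\dv(u^2Z).
$$
Integrate over $\{r\ge-R\}$. The cusps give no boundary term, since $u^2Z$ is bounded there. On $\{r=-R\}$ the outward component of $Z$ is $-s+O(e^{-2R})$, by \eqref{funnel}. Thus $Q_R(u)\ge-O(e^{-(1+2s)R})$.
\end{proof}

\subsection{The shape of the model eigenfunction}\label{ss:shape}

We begin with a maximum principle.

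\begin{lemma}\label{mp}
Let $k=XU+cU$, where $X\ne0$ is a Killing field and $c\in\mathbb R$. Every component $\Omega$ of $\{x\in T:k(x)\ne0\}$ contains a point of $\partial T$ at which the normal derivative of $k$ is non-zero. Moreover, $XU\not\equiv0$.
\end{lemma}

\begin{proof}
The Killing fields annihilating $U$ form a $\Gamma_w$-invariant subspace. The adjoint action of a non-elementary group is irreducible and $U$ is not constant, so this subspace is zero.

Suppose that the first claim fails for $\Omega$. Since $\Delta k=-\lambda k$, we have $\dv(U^2\nabla(k/U))=0$. Multiply by the locally Lipschitz function $\mathbf 1_\Omega\, k/U$ and integrate over $T\cap\{r\ge-R\}$. The sides of $T$ contribute nothing, and by \eqref{funnel} the contribution of $\{r=-R\}$ is $O(e^{-(1+2s)R})$. Hence $k/U$ is constant on $\Omega$, and everywhere by analyticity. So $XU$ is a multiple of $U$. It vanishes at $v$, and therefore identically, which is a contradiction.
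\end{proof}

\begin{lemma}\label{mono}
We have $\eta>0$ in the interior of $E$, and $U_r>0$ on $T\setminus E$. Furthermore, $K>0$ on the strip $\{0<t<w,\ r<h+2d\}$.
\end{lemma}

\begin{proof}
Steps 1 and 2 deduce everything from the inequality $\eta\ge0$. Steps 3 and 4 prove that inequality.

\medskip\noindent{\bf Step 1 (The radial derivative).}
Let $D=U_r\cosh r$. Differentiating the equation for $U$ gives
$$
\dv\bigl(U^2\nabla(D/U)\bigr)=U(\Delta+\lambda)D=-2\lambda U^2\sinh r .
$$
Also $D/U$ is even across $E_0$ and $E_w$. Hence it has no local minimum at a point of $T$ with $0<r<\rho_*(t)$. It is positive for $r\le0$. So if $\eta\ge0$, then \eqref{onE} gives $U_r>0$ on $T\setminus E$.

\medskip\noindent{\bf Step 2 (Five tiles).}
Assume that $\eta\ge0$. Then on each side of each tile, $\nabla U$ is a non-negative multiple of the oriented tangent. If $t$ is non-increasing along the three oriented sides of a tile, then $K\ge0$ on its boundary. Lemma~\ref{mp}, moved to that tile, then gives $K\ge0$ on the whole tile. This applies to $T$.

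Let $T_1$ and $\mathfrak b$ be the reflections of $T$ and of $\{r=0\}$ in the line through $E$. Let $T_2,T_3,T_4$ be the next three tiles along $\mathfrak b$, starting across the infinite side of $T_1$ at $v$. The finite sides of $T_1,\dots,T_4$, with their orientations, are
$$
m\to v,\qquad m'\to v,\qquad m'\to v',\qquad m''\to v'.
$$
Here $m'=(h+d,0)$ and $v'=(h+2d,0)$, and $[v',m'']$ leaves $v'$ into $\{t>0\}$ at angle $\pi/3$ with $\partial_r$. So $t$ is non-increasing along these sides. The infinite sides cross the curve
$$
\mathfrak b=\{\tanh r=\tanh2a\cosh(w-t)\}
$$
orthogonally at points with $t\le w$, and point to the side of $\mathfrak b$ containing $\{r=0\}$. So $t$ is non-increasing along them too. Thus $K\ge0$ on $T\cup T_1\cup\dots\cup T_4$.

This union is bounded by the line $\{t=w\}$, the ray $\{t=0,\ r\le h+2d\}$, the segment $[v',m'']$ and the infinite side at $m''$. On the segment we have $r\ge h+2d$, by convexity of the distance to a geodesic. The infinite side meets $\mathfrak b$ at distance $4w$ from $\{t=w\}$. By the formula for right-angled pentagons, along it
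$$
\cosh r\ge\sinh2a\sinh4w=2\sqrt3\cosh h\cosh w\cosh2w.
$$
By \eqref{trig}, this exceeds $\cosh h\,(2\cosh2w+1)=\cosh(h+2d)$. Hence the union contains the strip.

On the strip $K$ is non-negative, superharmonic and not identically zero, so it is positive. By Hopf's lemma, $K_t\ne0$ at $m$ and $v$. By \eqref{onE}, $\eta>0$ inside $E$ and $\eta'\ne0$ at both ends.

\medskip\noindent{\bf Step 3 (Large $w$).}
For large $w$ we have $\cosh h<4$. Suppose that in this case $\varepsilon=\max_E(-\eta/U)$ is positive. By Step 1 and \eqref{onE}, $U_r\ge-\frac12\varepsilon U\cosh h$ on $T$.

Let $X$ be the Killing field which translates along $E$ with unit speed. Then $XU=0$ on $E_w$ and $XU=\frac12U_r$ on $E_0$. On $E$ we have $XU=\eta$, and the normal derivative of $XU$ vanishes. Lemma~\ref{mp} now gives $XU+\frac14\varepsilon U\cosh h\ge0$ on $T$. Restricting to $E$, we obtain $\varepsilon\le\frac14\varepsilon\cosh h$, a contradiction.

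\medskip\noindent{\bf Step 4 (All $w$).}
If $w_n\to w$, then any limit of the conformal measures of $\Gamma_{w_n}$ is conformal for $\Gamma_w$. It gives no mass to the open arc $\{r=-\infty\}$, and is therefore supported on the limit set. By uniqueness, $U$ and its derivatives depend continuously on $w$. So the set of $w$ with $\eta\ge0$ is closed. It is open by the last sentence of Step 2, because $\eta$ always vanishes at $m$ and $v$. By Step 3 it is all of $(0,\infty)$.
\end{proof}

\begin{lemma}\label{level}
Along every level curve of $U$ in the interior of $T$, the function $|\nabla U|$ strictly decreases as $t$ increases.
\end{lemma}

\begin{proof}
Let $X\ne0$ be a Killing field. We first show that $XU$ and its gradient have no common zero in the interior of $T$.

By Lemma~\ref{mono}, on each open side $XU$ is a constant times a positive function. One of the two signs, say the negative one, therefore occurs on at most one side. Every component of $\{XU<0\}\cap T$ meets $\partial T$ by Lemma~\ref{mp}, so this set is connected, and so is its part in the interior of $T$. Near a common zero $x$, the eigenfunction $XU$ has at least four sectors of alternating sign. Joining two negative sectors gives a Jordan curve through $x$, in the interior of $T$, on which $XU<0$ except at $x$. This curve encloses a component of $\{XU>0\}$, contrary to Lemma~\ref{mp}.

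Now let $\mathbf e$ be a unit tangent to a level curve at an interior point $x$, and suppose that $\Hess U(\mathbf e,\nabla U)=0$. Consider the Killing fields with $X(x)=\mathbf e$. Their covariant derivative at $x$ is an arbitrary skew-symmetric map. For all of them, $XU$ and its derivative in the direction $\nabla U$ vanish at $x$. The derivative in the direction $\mathbf e$ is $\Hess U(\mathbf e,\mathbf e)+\langle\nabla_{\mathbf e}X,\nabla U\rangle$, which vanishes for a suitable $X$. We have just excluded this. So the derivative of $|\nabla U|$ along the level curves has constant sign.

By Lemma~\ref{mono}, the level curves are graphs over $t$. The curve $\{U=U(m)\}$ is a graph over $(0,w)$ and tends to $m$ as $t\to w$. Along it $|\nabla U|$ is positive and tends to zero, which determines the sign.
\end{proof}

\begin{lemma}\label{second}
On $E$ we have $\eta'\le\lambda U$.
\end{lemma}

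\begin{proof}
For $s\le\frac12$ this follows from \eqref{universal}, since $s^2\le\lambda$. The case $s>\frac12$ is proved in the appendix.
\end{proof}

Define $\widehat U$ on $\{0\le t\le w\}$ as follows. On $T$ it equals $U$. For $r>\rho_*(t)$ it equals the value of $U$ at the nearest point of $E$. This function is $C^1$, because $\nabla U$ is tangent to $E$ and vanishes at $v$. Put
$$
\Pi=\lambda\widehat U^2-|\nabla\widehat U|^2,\qquad P(t)=\Pi(\rho_*(t),t).
$$

\begin{prop}\label{Pfunction}
We have $P'\le0$. For $0<t<w$, we have $\Pi(r,t)<P(t)$ if $r<\rho_*(t)$, and $\Pi(r,t)\ge P(t)$ if $r>\rho_*(t)$.
\end{prop}

\begin{proof}
The derivative of $\Pi$ along $E$ towards $v$ is $2\eta(\lambda U-\eta')\ge0$. Since $t$ decreases in this direction, $P'\le0$.

Let $x=(r,t)$ with $r<\rho_*(t)$. If $U(x)\le U(m)$, then $\Pi(x)<\lambda U(m)^2=P(w)\le P(t)$. Otherwise the level curve through $x$ reaches $E$ at some $t'>t$, and Lemma~\ref{level} gives $\Pi(x)<P(t')\le P(t)$.

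If $r>\rho_*(t)$, then the nearest point of $E$ has coordinate $t'\le t$, because $\partial_r$ makes an angle at most $\pi/2$ with the oriented side $E$. The projection onto $E$ is $1$-Lipschitz, so $\Pi(x)\ge P(t')\ge P(t)$.
\end{proof}

We will use this through the energy of a single perpendicular,
$$
\mathcal E(\rho,t)=\lim_{R\to\infty}\Bigl(-\int_{-R}^\rho\Pi(r,t)\cosh r\,dr+sU(-R,t)^2\cosh R\Bigr).
$$
The $R$-derivative of the expression in brackets is
$$
\bigl((U_r-sU)^2-s(1-\tanh R)U^2\bigr)\cosh R+U_t^2/\cosh R.
$$
By \eqref{funnel}, this and its $t$-derivative are $O(e^{-(1+2s)R})$. So the limit is uniform and may be differentiated in $t$. Let
$$
B(t)=\int_{-\infty}^{\rho_*(t)}\frac{U_t^2}{\cosh r}\,dr .
$$
Then $B(0)=B(w)=0$, and $B>0$ on $(0,w)$.

\begin{lemma}\label{fibre}
There is a constant $C_0$ such that the function
$$
\Phi(S,t)=C_0-P(0)S+2B(t)+\int_0^tP'(\tau)\bigl(S_*(\tau)-S\bigr)\,d\tau
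$$
has the following properties.
\begin{enumerate}
\item $\mathcal E(\rho,t)\le\Phi(\sinh\rho,t)$, and the inequality is strict if $0<t<w$ and $\rho<\rho_*(t)$.
\item $\int_0^w\Phi(S_*(t),t)\,dt=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal E_*(t)=\mathcal E(\rho_*(t),t)$. Green's formula on $T$ and \eqref{funnel} give $\int_0^w\mathcal E_*=0$.

Differentiate $\mathcal E_*-2B$, integrate the term $2U_rU_{rt}\cosh r$ by parts, and use the equation
$$
(U_r\cosh r)_r+U_{tt}/\cosh r+\lambda U\cosh r=0.
$$
Only boundary terms remain. The one at $r=-R$ is $2(sU-U_r)U_t\cosh R$, which tends to zero. On $E$ we have $U_r=\rho_*'U_t/\cosh^2\rho_*$, and so
\begin{align*}
(\mathcal E_*-2B)'&=\rho_*'\Bigl((U_r^2-\lambda U^2)\cosh\rho_*-\frac{U_t^2}{\cosh\rho_*}\Bigr)+2U_rU_t\cosh\rho_*\\
&=-PS_*'.
\end{align*}
With $C_0=\mathcal E_*(0)+P(0)S_*(0)$, it follows that
$$
\Phi(S,t)=\mathcal E_*(t)-P(t)\bigl(S-S_*(t)\bigr).
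$$
This proves part 2. Part 1 follows by integrating the inequalities of Proposition~\ref{Pfunction} between $\rho_*(t)$ and $\rho$, and by continuity for $t=0,w$.
\end{proof}

\subsection{Folding the spine}\label{ss:fold}

Let $\Gamma$ be torsion-free and $w=w(\Gamma)$. The next result involves only the geometry of $G$.

\begin{prop}\label{fold}
There is a $1$-Lipschitz function $\varphi:G\to[0,w]$ with the following properties.
\begin{enumerate}
\item It vanishes where $\rho\ge h$. On each edge it takes every value in $(0,w)$ at most twice, and $|\varphi'|=1$ almost everywhere on $\{0<\varphi<w\}$.
\item For every $\tau\in(0,w)$,
$$
\int_{\{\varphi>\tau\}}\bigl(S_*(\tau)-S\bigr)\ \ge\ N\int_\tau^w\bigl(S_*(\tau)-S_*(t)\bigr)\,dt .
$$
\end{enumerate}
\end{prop}

\begin{proof}
The left side of the inequality would be largest for the function
$$
\iota=\begin{cases}0&\text{if }\rho\ge h,\\ \rho_*^{-1}(\rho)&\text{if }a\le\rho\le h,\\ w&\text{if }\rho\le a,\end{cases}
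$$
since $\iota>\tau$ exactly where $S<S_*(\tau)$. However, $\iota$ has the wrong slopes. We construct a function with the right slopes which stays close enough to $\iota$.

\medskip\noindent{\bf Step 1 (Arcs).}
By \eqref{edge}, an open edge meets $\{\rho<h\}$ in at most one interval. We call this an \emph{arc}, and its endpoints \emph{nodes}. An end of an arc is \emph{upper} if $\rho$ strictly decreases on entering the arc there, and \emph{lower} otherwise. An arc has either two upper ends, or one upper end and one lower end of smaller height. A lower end lies at a vertex with $\rho<h$.

For an arc $e$, define $z_e>0$ by $\tanh a_e\cosh z_e=\tanh h$. On the part $|t|\le z_e$ of the geodesic \eqref{edge} put $D_e=z_e-|t|$. This is the distance from the level $\rho=h$. Where this geodesic leaves $e$, we still define $\rho$, $S$ and $\iota$ on it by \eqref{edge}. Call $e$ \emph{steep} if $z_e\ge w$, and \emph{shallow} otherwise.

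Since $(\frac d{dt}\tanh\rho)^2=\tanh^2\rho-\tanh^2a_e$, at a given height $\rho$ changes faster when $z_e$ is larger. This has three consequences.
\begin{enumerate}
\item[(a)] At a given height, $D_e$ is non-increasing as a function of $z_e$.
\item[(b)] If $e$ is shallow, then $\iota$ is $1$-Lipschitz and $\iota\le D_e<w$.
\item[(c)] If $e$ is steep, then $\iota\ge\min(w,D_e)$. Moving towards the foot, $\iota$ increases at rate at least $1$ until it equals $w$.
\end{enumerate}

\medskip\noindent{\bf Step 2 (Values at the nodes).}
We treat the nodes in order of decreasing height. By Lemma~\ref{vertex}, a node $q$ is the lower end of at most one arc. If there is such an arc $e$, with upper end $q'$ and length $|e|$, put
$$
\varphi(q)=\min\bigl(\iota(q),\ \varphi(q')+|e|\bigr).
$$
Otherwise put $\varphi(q)=\iota(q)$. We claim that at every end $q$ of every arc $e$,
\begin{equation}\label{invariant}
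\begin{aligned}
\varphi(q)&=\iota(q)&&\text{if $e$ is shallow},\\
\min(w,D_e(q))\le\varphi(q)&\le\iota(q)&&\text{if $e$ is steep}.
\end{aligned}
\end{equation}
If $\varphi(q)=\iota(q)$, this follows from (c). Otherwise $\varphi(q)=\varphi(q')+|e_1|<\iota(q)$ for the arc $e_1$ with lower end $q$. By (b) and the claim at $q'$, the arc $e_1$ is not shallow. The claim at $q'$ then gives $\varphi(q)\ge\min(w,D_{e_1}(q))$. By Lemma~\ref{vertex}, the other arcs $e$ at $q$ have $z_e>z_{e_1}$. They are steep, and (a) completes the induction.

\medskip\noindent{\bf Step 3 (The function).}
Put $\varphi=0$ on $\{\rho\ge h\}$. On an arc with ends $q,q'$ put
$$
\varphi(x)=\min\bigl(w,\ \varphi(q)+|x-q|,\ \varphi(q')+|x-q'|\bigr).
$$
The \emph{descent} of an end $q$ of $e$ is the segment of the geodesic \eqref{edge} from $q$ to the foot. On it we define $\varphi_q(x)=\min(w,\varphi(q)+|x-q|)$. By \eqref{invariant}, (b) and (c),
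\begin{equation}\label{between}
\varphi_q\text{ lies between }\iota\text{ and }\min(w,D_e).
\end{equation}
We check that $\varphi$ takes the values of Step 2 at the nodes, and that the following hold.
\begin{enumerate}
\item[(d)] If both ends are upper, then on the descent of either end $q$, the function $\varphi$ lies between $\iota$ and $\varphi_q$.
\item[(e)] If $q'$ is upper and $q$ is lower, then $\varphi$ lies between $\iota$ and $\varphi_{q'}$ on the arc, and $\varphi_q$ lies between $\iota$ and $\varphi_{q'}$ on the descent of $q$.
\end{enumerate}
For a shallow arc all of this holds because $\iota$ is $1$-Lipschitz and agrees with $\varphi$ at both ends. For a steep arc with two upper ends, \eqref{invariant} shows that $\varphi_q=\varphi_{q'}=w$ at the foot. So $\varphi=\varphi_q$ on the descent of $q$, and likewise for $q'$. For a steep arc with lower end $q$, (c) gives $\varphi_{q'}(q)\le\iota(q)$, and hence $\varphi(q)=\varphi_{q'}(q)$. So $\varphi$ and $\varphi_q$ are both restrictions of $\varphi_{q'}$.

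Thus $\varphi$ is continuous, and part 1 follows from its definition.

\medskip\noindent{\bf Step 4 (One descent).}
Fix $\tau$ and write $c=S_*(\tau)$, $S_0=\sinh h$. For a constant $\theta\in(0,1)$, chosen below, and a function $\psi$, let
$$
f[\psi]=(c-S)\mathbf 1_{\{\psi>\tau\}}-\theta(S_0-S).
$$
Pointwise, $f[\psi]$ does not decrease when $\psi$ is moved towards $\iota$.

Consider a descent of length $\ell$ which starts at height $\rho_0\le h$ with value $\varphi_0$. At distance $\sigma$ from the start, its height satisfies
$$
\tanh\rho=\tanh\rho_0\,(\cosh\sigma-\tanh\ell\sinh\sigma).
$$
Write $S_\ell(\sigma)=\sinh\rho$. This is a convex function of $\ell$, since the right side above is convex in $\ell$ and $y\mapsto y/\sqrt{1-y^2}$ is increasing and convex on $(0,1)$. The area
$$
A(\ell)=\int_0^\ell S_\ell\,d\sigma=\arctan(\sinh\rho_0\tanh\ell)
$$
is concave, and $A'\le S_0$.

Let $I(\ell)=\int_0^\ell f[\varphi_0+\sigma]\,d\sigma$ and $\tau_0=\max(\tau-\varphi_0,0)$. For $\ell\le\tau_0$, the function $I(\ell)=-\theta(S_0\ell-A(\ell))$ is non-increasing. For $\ell\ge\tau_0$,
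$$
I(\ell)=c(\ell-\tau_0)-\theta S_0\ell-(1-\theta)A(\ell)+\int_0^{\tau_0}S_\ell(\sigma)\,d\sigma
$$
is convex. Since $I(0)=0$, we conclude that
\begin{equation}\label{quasi}
I(\ell_1)\le\max\bigl(0,I(\ell_2)\bigr)\qquad\text{for }0\le\ell_1\le\ell_2 .
\end{equation}

Write $H$ for $I$ in the case $\rho_0=h$, $\varphi_0=0$. Let $S^z(t)$ be the value of $S$ at distance $t$ from the foot on such a descent of length $z$. There $\tanh\rho=\tanh h\cosh t/\cosh z$, so $\partial_zS^z<0$. For $z>\tau$,
$$
H(z)=\int_0^{z-\tau}(c-S^z)\,dt-\theta\int_0^z(S_0-S^z)\,dt.
$$
At $z=w$ both integrands vanish at their upper limits. We therefore have $H'(w)=0$ for the choice
$$
\theta=\frac{\int_0^{w-\tau}\partial_zS^z\,dt}{\int_0^{w}\partial_zS^z\,dt}\bigg|_{z=w}\in(0,1).
$$
As $H$ is non-increasing on $[0,\tau]$ and convex on $[\tau,\infty)$, it follows that
\begin{equation}\label{Hmin}
H(w)=\min_{z\ge0}H(z)\le0 .
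\end{equation}

\medskip\noindent{\bf Step 5 (Summation).}
For an end $q$ of an arc $e$, let $I_q$ be the integral of $f[\varphi_q]$ over its descent. By \eqref{between}, $I_q$ is at least the integral of $f[D_e]$ over the same segment.

Follow the geodesic \eqref{edge} from height $h$ down to the foot. The function $f[D_e]$ is non-positive while $D_e\le\tau$. Afterwards it equals $c-\theta S_0-(1-\theta)S$, which increases. So it changes sign at most once, from negative to positive. Its total integral is $H(z_e)$, and the descent of $q$ is a final segment. By \eqref{Hmin},
\begin{equation}\label{Iq}
I_q\ge\min\bigl(0,H(z_e)\bigr)\ge H(w).
\end{equation}

By (d), an arc with two upper ends has $\int_ef[\varphi]\ge I_q+I_{q'}$. By (e), an arc with upper end $q'$ and lower end $q$ has $\int_ef[\varphi]\ge I_{q'}-I_q$. On $\{\rho\ge h\}$ we have $f[\varphi]\ge0$. Hence
$$
\int_Gf[\varphi]\ \ge\sum_{q\text{ upper}}I_q-\sum_{q\text{ lower}}I_q .
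$$
Pair each lower end $q_1$ with an upper end $q_2$ at the same vertex. By Lemma~\ref{vertex} the pairs are disjoint, and the descent of $q_2$ is the longer one. The two descents start at the same height with the same value. So \eqref{quasi} and \eqref{Iq} give
$$
I_{q_2}-I_{q_1}\ge\min(0,I_{q_2})\ge H(w).
$$
Each unpaired upper end also contributes at least $H(w)$. There are at most $N$ upper ends by \eqref{euler}, and $H(w)\le0$. Therefore $\int_Gf[\varphi]\ge NH(w)$. By \eqref{totals}, the terms containing $\theta$ on the two sides are equal. Cancelling them gives part 2.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Passing to a finite index subgroup changes neither the limit set nor $w(\Gamma)$. In particular, equality holds for the finite index subgroups of $\Gamma_w$. It is therefore enough to assume that $\delta(\Gamma)\le s=\delta_w$ and to show that $\Gamma$ is conjugate to such a subgroup.

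Suppose first that $\Gamma$ is torsion-free. On the perpendicular to $\partial\Sigma$ which ends at $x\in G$, extended backwards through the funnel, define
$$
u=\widehat U(r,\varphi(x)),\qquad-\infty<r\le\rho(x).
$$
On the perpendiculars which run into a cusp, put $u=\widehat U(r,0)$. All perpendiculars ending at $x$ give the same value there, so $u$ is continuous and locally Lipschitz. It equals $U(v)$ wherever $r\ge h$, and it is $O(e^{sr})$ in the funnels. Since $|\varphi'|\le1$, we have $|\nabla u|\le|\nabla\widehat U|(r,\varphi(x))$ almost everywhere. Lemmas \ref{minmax} and \ref{fibre} now give
\begin{equation}\label{chain}
0\le\tfrac12\liminf_{R\to\infty}Q_R(u)\le\int_G\mathcal E(\rho,\varphi)\le\int_G\Phi(S,\varphi).
\end{equation}
Subtract $N\int_0^w\Phi(S_*(t),t)\,dt=0$ from the right side. By \eqref{totals} the terms $C_0-P(0)S$ cancel, and we are left with
\begin{align*}
\int_G\Phi(S,\varphi)={}&2\Bigl(\int_GB(\varphi)-N\int_0^wB\Bigr)\\
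&+\int_0^wP'(\tau)\Bigl(\int_{\{\varphi>\tau\}}(S_*(\tau)-S)-N\int_\tau^w(S_*(\tau)-S_*)\Bigr)d\tau .
\end{align*}
The first term is non-positive by part 1 of Proposition~\ref{fold}, by \eqref{euler}, and because $B(0)=B(w)=0$. The second is non-positive by part 2 of Proposition~\ref{fold} and $P'\le0$. So both terms vanish, and equality holds throughout \eqref{chain}.

Since $B>0$ on $(0,w)$, the vanishing of the first term forces equality in \eqref{euler}. Thus there are no cusps and $G$ is trivalent. It also forces $\varphi$ to take almost every value in $(0,w)$ twice on each edge. Each edge then has length at least $2w$, and by \eqref{totals} exactly $2w$. So $0<\varphi<w$ almost everywhere, and
$$
\int_GS_*(\varphi)=N\int_0^wS_*=\int_GS.
$$
The strict inequality in Lemma~\ref{fibre} gives $\rho\ge\rho_*(\varphi)$, and therefore $\rho=\rho_*(\varphi)$.

Every edge thus has $a_e=a$ and runs from height $h$ to height $h$. It has hyperbolic length $2d$ and meets the perpendiculars at its ends at angle $\pi/3$. Consequently the lift of $G$ to $\mathbb H^2$ is congruent to $\mathcal T_w$.

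For general $\Gamma$, apply this argument to a torsion-free subgroup of finite index, which exists by Selberg's lemma. The lifted spine depends only on the limit set, so $\Gamma$ preserves it, with finitely many orbits of edges. By \S\ref{ss:model}, $\Gamma$ is conjugate to a finite index subgroup of $\Gamma_w$. \qed

\section{Applications}\label{sec:app}

\subsection{Proof of Theorem~\ref{moduli}}

All the surfaces in question have the stated value of $w$, so their entropy is at least $\delta_w$. In the case of equality, the surface covers the model. Its core is then glued from copies of the hexagon with sides alternately $2w$ and $2a$, along the sides of length $2a$. The gluing is recorded by the spine, which is a trivalent ribbon graph of genus $g$ with $n$ faces.

Conversely, gluing hexagons according to any such graph gives a finite cover of the model, with that graph as its spine. Such graphs exist, since they are dual to ideal triangulations. A face with $k$ sides corresponds to a boundary geodesic made of $k$ segments of length $2w$. \qed

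\subsection{Proof of Theorem~\ref{pants}}

Here $w=L/12$ and the graph has two vertices. There are two trivalent ribbon graphs of genus zero with three faces. The theta graph has faces with $2,2,2$ sides, and gives the lengths $(L/3,L/3,L/3)$. The dumbbell has faces with $4,1,1$ sides, and gives the lengths $(2L/3,L/6,L/6)$. \qed

\subsection{Proof of Theorem~\ref{spectrum}}

By the theorem of Elstrodt, Patterson and Sullivan (see~\cite{S87}), $\lambda_0=\frac14$ if $\delta\le\frac12$, and $\lambda_0=\delta(1-\delta)$ if $\delta\ge\frac12$. This function of $\delta$ is non-increasing, and strictly decreasing on $[\frac12,1]$. The result follows from Theorem~\ref{main}. \qed

\appendix
\section{The second derivative estimate}

We prove Lemma~\ref{second} for $s>\frac12$. The positivity of $K$ well beyond $E$ will show that its first Fourier mode dominates on $E$.

By \eqref{crude} we have $w<\log2$, so $\omega=\pi/w>4.5$. Put $\xi=2\arctan e^r\in(0,\pi)$. Then $\sin\xi=1/\cosh r$ and the metric is $(d\xi^2+dt^2)/\sin^2\xi$. Let $\xi_0$ and $\xi_1$ correspond to $r=h$ and $r=h+2d$. By \eqref{trig},
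$$
\tan\frac{\xi_1-\xi_0}2=\frac{\sinh d}{\cosh(h+d)}=\frac{\tanh w}{\sqrt3}.
$$
The function $\arctan(\tanh w/\sqrt3)$ is concave and vanishes at $0$. At $w=\log2$ it equals $\arctan(\sqrt3/5)>\frac13$. Hence
\begin{equation}\label{modulus}
\omega(\xi_1-\xi_0)>\frac{2\pi}{3\log2}>3.02 .
\end{equation}

\medskip\noindent{\bf Step 1 (Fourier modes).}
The function $K$ is odd and $2w$-periodic in $t$, so $K=\sum_{j\ge1}b_j(\xi)\sin j\omega t$. For $j\ge0$, let $\psi_j=\xi^s(1+O(\xi^2))$ be the solution of
$$
\psi_j''=\bigl(j^2\omega^2-\lambda/\sin^2\xi\bigr)\psi_j .
$$
By \eqref{funnel}, $b_j$ is a multiple of $\psi_j$, and the mean of $U$ in $t$ is a multiple of $\psi_0$. In particular $\psi_0>0$. Put $p_j=\psi_j'/\psi_j$ and $q_j=j\omega\coth j\omega\xi$. The Wronskians of $\psi_j$ with $\psi_i$ and with $\sinh j\omega\xi$ vanish at $0$. So Sturm comparison gives
$$
\psi_j>0,\qquad p_0\le p_1\le p_j\le q_j\qquad(j\ge1).
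$$
The function $\psi_1\psi_j\bigl((p_j-p_1)-(q_j-q_1)\bigr)$ also vanishes at $0$, and its derivative is $\psi_1\psi_j(q_j-q_1)(q_j+q_1-p_j-p_1)\ge0$. Thus $p_j-p_1\ge q_j-q_1$. For $\xi\ge\pi/2$ we have $\coth\omega\xi<1.001$, and therefore
\begin{equation}\label{rates}
p_j\le1.001\,j\omega,\qquad p_j-p_1\ge0.999\,(j-1)\omega .
\end{equation}

Next we show that $p_1+\cot\xi>0$ on $[\pi/2,\xi_0]$. This holds at $\pi/2$, where $p_0>0$. At a zero, the derivative of this function would be $\omega^2+1-(\lambda+2)\cosh^2r$. This is positive, because
$$
(\lambda+2)\cosh^2h\le\frac94\Bigl(\frac43+\frac1{3w^2}\Bigr)<1+\frac{\pi^2}{w^2}.
$$
So there is no first zero. Thus on $[\pi/2,\xi_0]$ the function $\psi_1\sin\xi$ increases, and $p_j>0$ for $j\ge1$.

\medskip\noindent{\bf Step 2 (The first mode dominates).}
By Lemma~\ref{mono} we have $b_1>0$. Since $|\sin jx|\le j\sin x$ on $[0,\pi]$, we also have $|b_j(\xi_1)|\le jb_1(\xi_1)$. By \eqref{modulus}, \eqref{rates} and $e^3>20$,
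$$
|b_j|\le j\,20^{1-j}\,b_1\qquad\text{on }[\pi/2,\xi_0].
$$
Moreover $\sum_{j\ge2}j^220^{1-j}=1.05/0.95^3-1<0.225$. Hence on $E$,
$$
|\nabla K|\le1.001\cdot1.225\,\omega b_1(\xi)\sin\xi\le1.227\,\omega b_1(\xi_0)\sin\xi_0,
$$
whereas $|\nabla K(v)|\ge0.775\,\omega b_1(\xi_0)\sin\xi_0$. So $|\nabla K|\le1.6\,|\nabla K(v)|$ on $E$.

\medskip\noindent{\bf Step 3 (Conclusion).}
Let $M=U(v)$. Since $U$ is invariant under a rotation of order three about $v$, its Hessian there is $-\frac12\lambda M$ times the metric. Thus
$$
|\nabla K(v)|=\tfrac12\lambda M\cosh h=\tfrac1{\sqrt3}\lambda M\cosh a.
$$
By \eqref{onE} and Step 2, $|\eta'|\le1.6\,\lambda M/\sqrt3<0.93\,\lambda M$ on $E$.

Finally, $\cosh d\le2.5/\sqrt3<\cosh1$, so $d<1$. Since $\eta$ vanishes at both ends of $E$, we obtain $M-U\le\frac14\lambda Md^2\le M/16$ on $E$. Therefore $\eta'<0.93\,\lambda M<\lambda U$. \qed

\end{document}
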